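\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\stmt}[2]{\par\medskip\noindent{\bf #1.} {\sl #2}\par\medskip}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Fq}{{\mathbb F}_q}
\newcommand{\g}{\mathfrak g}
\newcommand{\tp}[1]{{}^t\!#1}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\St}{St}

\begin{document}

\title{Wave fronts for classical $p$-adic groups:\\ unipotent reduction and depth zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $F$ be a non-archimedean local field of characteristic zero, whose residue field $\Fq$ has odd characteristic $p$. Let $V$ be a non-degenerate quadratic space of dimension at least $3$ over $E=F$, a symplectic space over $E=F$, or a hermitian space over the unramified quadratic extension $E$ of $F$. We speak of the orthogonal, symplectic and unitary cases. Let $G$ be the identity component of the isometry group of $V$ and $\g$ its Lie algebra. We assume that $G$ splits over an unramified extension, which is a restriction only for even orthogonal groups. We do not assume that $G$ is quasi-split.

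An irreducible representation $\pi$ of $G(F)$ has {\it unipotent reduction} if it contains a unipotent representation of the reductive quotient of some parahoric subgroup. Lusztig \cite{L5}, and Solleveld \cite{S2} for non-adjoint groups, attach a Langlands parameter to such a $\pi$. We normalize it so that tempered representations have bounded parameters. Its restriction to $SL(2,{\mathbb C})$ is described by a partition $\lambda(\pi)$. We write $D$ for the Aubert--Zelevinsky involution and $d$ for the duality of Spaltenstein and Barbasch--Vogan, recalled in 1.2.

Near the identity, the character of any irreducible $\pi$ has Harish-Chandra's expansion $\sum_{\cal O}c_{\cal O}(\pi)\hat I_{\cal O}$, where ${\cal O}$ runs over the nilpotent orbits of $\g(F)$ and $I_{\cal O}$ is the orbital integral. Let $\WF(\pi)$ be the set of maximal elements, for the dominance order, among the Jordan types of the orbits with $c_{\cal O}(\pi)\neq0$. Jordan types classify geometric orbits, up to the outer automorphism for $SO(2n)$. When $\WF(\pi)$ has one element, this element is the {\it wave front} of $\pi$.

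\stmt{Theorem 1}{For every irreducible representation $\pi$ of $G(F)$ of unipotent reduction, $\WF(D(\pi))=\{d(\lambda(\pi))\}$. In particular, every irreducible representation of unipotent reduction has a wave front.}

Waldspurger \cite{W3} proved this formula for $G=SO(2n+1)$, $\pi$ tempered and $p>6n+4$. For the same groups he then treated the case where $D(\pi)$ is tempered \cite{W4}. For inner forms of split groups and large $p$, Ciubotaru, Mason-Brown and Okada proved it when $\pi$ has real infinitesimal character \cite{CMO1,CMO2} or is supercuspidal \cite{CMO3}. They also showed that it can fail in type $E_7$ when the infinitesimal character is not real \cite[\S1.4]{CMO2}. That $d(\lambda(\pi))$ is an upper bound is a case of a conjecture of \cite{CK,HLLS}. For unipotent representations of $SO(2n+1)$ this bound is deduced from \cite{W3} in \cite{HLLS}. For split classical groups and large $p$ it is proved conditionally in \cite{AC}, and an unconditional proof is announced in \cite{HLLS}. These last works do not give equality for each representation. Theorem 1 does, with no condition on the parameter and for every odd $p$.

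It is conjectured in \cite{W3}, following \cite{MW}, that every irreducible representation of $SO(2n+1)$ has a wave front. Tsai \cite{T1,T2} found counterexamples of positive depth for unitary groups. In depth zero the statement holds for supercuspidal representations \cite{AGS,CMO3}, and Okada conjectured a stronger form of it for all irreducible representations \cite[Introduction]{Ok}. Our second theorem disproves both conjectures. Thus the existence assertion of Theorem 1 does not extend to depth zero.

\stmt{Theorem 2}{Let $G=SO(2n+1)$.

(i) Suppose $q\geq7$. If $G$ is not split and $n\geq4$, there is an irreducible representation $\pi$ of depth zero with
$$\WF(\pi)=\{(2n-3,1,1,1,1),\ (2n-5,3,3)\}.$$
If $G$ is split and $n\geq6$, there is one with
$$\WF(\pi)=\{(2n-5,3,1,1,1),\ (2n-7,5,3)\}.$$

(ii) Let $h\geq1$ and $n=12\cdot2^h-3$. Whether or not $G$ is split, there is a square-integrable irreducible representation $\pi$ of depth zero such that $\WF(\pi)$ consists of $2^h$ orbits, of pairwise distinct dimensions.}

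For $n\leq3$ the orthogonal partitions of $2n+1$ are totally ordered, so the bound $n\geq4$ is optimal. We do not decide the conjecture for the split groups $SO(9)$ and $SO(11)$, and we prove nothing for $p=2$.

Both proofs pass through the finite reductive quotients of $G(F)$. For large $p$, Barbasch--Moy \cite{BM} and Okada \cite{Ok} express $\WF(\pi)$ in terms of the representations of these quotients that occur in $\pi$. In Section 2 we prove their formula for classical groups and all odd $p$. The idea of moving a Moy--Prasad coset along a line in the building is due to Waldspurger and DeBacker, see \cite{De} and also \cite{CO,T2}. We use linear algebra in place of $\mathfrak{sl}_2$-triples, and positivity of multiplicities in place of the homogeneity theorem.

As in \cite{W2,W3}, the representations of the finite quotients are governed by Weyl groups. Section 1 proves an inequality and an existence statement about them. These play the role of \cite[1.9--1.13]{W3}, which rests on \cite[Chapter XI]{W1}; our proofs are direct and cover all the classical types at once. For Theorem 1 we then find, in the dual of a standard module, a representation of a finite quotient that can only come from the Langlands quotient. This is in the spirit of the use of lowest $W$-types in \cite{CMO1,CMO2}. Theorem 2 comes from one-dimensional modules of Hecke algebras of depth zero.

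\section{Combinatorics}

\subsection{Partitions}

A partition is a non-increasing infinite sequence of integers, almost all zero. For any sequence $\alpha$ put $S_k(\alpha)=\alpha_1+\dots+\alpha_k$. The dominance order, the transpose $\tp\alpha$, the sum $\alpha+\beta$ and the union $\alpha\cup\beta$ have their usual meanings. A {\it corner} of a partition $\alpha$ is an index $k\geq1$ with $\alpha_k>\alpha_{k+1}$. The function $k\mapsto S_k(\alpha)$ is concave, non-decreasing, and affine between corners. Hence, for partitions $\alpha,\beta$ and a constant $c\geq0$:

(1) if $S_k(\alpha)\leq S_k(\beta)+c$ at the corners of $\alpha$, then this holds for all $k$.

Let $s_\alpha$ be the Schur function. We have $s_\alpha s_\beta=\sum c^\gamma_{\alpha\beta}s_\gamma$ and, for two sets of variables, $s_\gamma(X,Y)=\sum c^\gamma_{\alpha\beta}s_\alpha(X)s_\beta(Y)$. The Littlewood--Richardson coefficients are non-negative, and

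(2) $c^\gamma_{\alpha\beta}\neq0$ implies $\alpha\cup\beta\leq\gamma\leq\alpha+\beta$; both extreme values of $\gamma$ have coefficient $1$.

\subsection{Duality}

Let ${\cal P}(V)$ be the set of partitions of $\dim V$ that are orthogonal, symplectic or arbitrary, according to the case. Let $\lambda$ be the Jordan type of a nilpotent orbit of the dual group. Define a partition $\lambda^\flat$ of $\dim V$ as follows. For $SO(2n+1)$ it is $\lambda\cup(1)$. For $Sp(2n)$ it is obtained by subtracting $1$ from the last of the largest parts of $\lambda$. Otherwise it is $\lambda$. Then $d(\lambda)$ is the largest $\mu\in{\cal P}(V)$ such that $\tp\mu\geq\lambda^\flat$.

Put $\theta_k=(-1)^{k-1}$, $(-1)^k$ or $0$ in the orthogonal, symplectic or unitary case respectively. Put $\iota=1$ in the symplectic case and $\iota=0$ otherwise. Thus $S_k(\theta)=1-\iota$ if $\theta_k=1$, and $S_k(\theta)=-\iota$ if $\theta_k\neq1$. For $\mu\in{\cal P}(V)$ we have:

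(1) if $\theta_k=1$, then $S_k(\tp\mu)\equiv\dim V\bmod2$;

(2) $\mu\leq d(\lambda)$ if and only if $S_k(\tp\mu)\geq S_k(\lambda)-\iota$ for all $k$.

Indeed, $\dim V-S_k(\tp\mu)=\sum_l\max(\mu_l-k,0)$, and if $\theta_k=1$ the odd terms of this sum occur in pairs. This gives (1). In (2) the condition is clearly necessary, and we must show that it implies $\tp\mu\geq\lambda^\flat$. For $SO(2n+1)$, if $\lambda$ has $l$ non-zero parts, $S_l(\tp\mu)\geq2n$ forces $S_{l+1}(\tp\mu)=2n+1$. For $Sp(2n)$, let $l$ be the multiplicity of $\lambda_1$. Only the indices $k<l$ need checking, and for them concavity gives $S_k(\tp\mu)\geq\frac kl(l\lambda_1-1)>k\lambda_1-1$.

\subsection{Symbols and finite classical groups}

We use the following theorem of Lusztig \cite[\S\S10--11]{L4}, refined in \cite{AA} and extended to good characteristic in \cite[\S\S14--15]{Ta}. Let $\sigma$ be an irreducible representation of a connected reductive group over $\Fq$. For a rational nilpotent element $Y$, let $\Gamma_Y$ be Kawanaka's generalized Gelfand--Graev representation.

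(1) There is a unique geometric nilpotent orbit ${\cal O}_\sigma$ such that $\sigma$ occurs in $\Gamma_Y$ for some $Y\in{\cal O}_\sigma$, and for no $Y$ outside the closure of ${\cal O}_\sigma$. Suppose that $\sigma$ belongs to the series of a semisimple element $s$, and to the family ${\cal F}$ of the Weyl group of its connected centralizer. Then the Springer representation of ${\cal O}_\sigma$ is the truncated induction of the special member of ${\cal F}\otimes\sgn$.

For a classical group, $\mu(\sigma)$ denotes the Jordan type of ${\cal O}_\sigma$. For a product of two classical groups, it denotes the union of the two Jordan types.

Let $Q$ be the cardinality of the residue field of $E$. Consider a space of dimension $n_0$ over this field, of the same kind as $V$. A Harish-Chandra series of unipotent representations of its isometry group has a Hecke algebra of type $B_N$, with parameters $Q^{2a},Q,\dots,Q$ and $a\geq0$. Here $a\in\Z$ for even orthogonal groups, $a\in\frac12+\Z$ for odd orthogonal and symplectic groups, and $a\in\frac14+\frac12\Z$ for unitary groups. The series is labelled by the bipartitions $(\alpha^+,\alpha^-)$ of $N$, the index character corresponding to $((N),\emptyset)$. The {\it symbol} of $(a,\alpha^+,\alpha^-)$ is the sequence $u=(u_1\geq u_2\geq\dots)$ obtained by sorting the numbers
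$$\alpha^i_k+ia-(k-1),\qquad i=\pm1,\quad k\geq1.$$
Up to a shift and an infinite tail, these are the entries of Lusztig's symbol \cite[Chapter 4]{L1}, \cite[\S13.8]{Ca}. So $u$ determines the family of the corresponding representations $\sigma$ of the identity component, and we write $\mu(u)=\mu(\sigma)$. Put $e_k(u)=1$ if $\theta_k=-1$ and $u_k=u_{k+1}$, and $e_k(u)=0$ otherwise.

\stmt{Lemma}{Let $\nu=\tp\mu(u)$ and $\tilde\nu_k=2u_k+k-\frac32+\frac12\theta_k$. Then $S_k(\nu)=S_k(\tilde\nu)+e_k(u)$. In particular, if $\theta_k=-1$ and $u_k-u_{k+1}\leq1$, then $k$ is not a corner of $\nu$.}

Proof. For a partition $\alpha$, let $B(\alpha)$ be the decreasing sequence $\frac12(\alpha_k-k)+\frac34$. In the unitary case, $\nu$ is the partition that labels $\sigma$, its $2$-core determines $a$, and its $2$-quotient is $(\alpha^+,\alpha^-)$. This says that $u=B(\nu)$, which is the assertion.

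In the other cases, let $\rho:\frac14+\frac12\Z\to a+\Z$ be the nearest point map, which is two-to-one. The usual recipe for the Springer correspondence \cite[\S13.3]{Ca} says that the Springer representation of $\mu=\mu(u)$ has symbol $\rho(B(\mu))$. Tensoring with $\sgn$ replaces a symbol by its complement in two copies of $a+\Z$, reflected by $x\mapsto1-x$. Likewise $B(\nu)$ is the complement of $B(\mu)$ in $\frac14+\frac12\Z$, reflected by $x\mapsto1-x$. Hence (1) gives $u=\rho(B(\nu))$, that is, $\tilde\nu_k-\nu_k\in\{0,\theta_k\}$.

Every $\tilde\nu_k$ has the parity of $n_0$. By 1.2(1), the parts of $\nu$ of the other parity, zeros included, occupy pairs of positions $(k,k+1)$ with $\theta_k=-1$. Since $\mu$ is special, the non-zero ones have even multiplicity, so the two parts of each pair are equal. Therefore $\tilde\nu$ is obtained from $\nu$ by replacing each such pair $(b,b)$ by $(b-1,b+1)$. For $\theta_k=-1$ we have $\tilde\nu_k-\tilde\nu_{k+1}=2(u_k-u_{k+1})-2$. So these pairs are exactly those with $e_k(u)=1$, and both assertions follow. $\square$

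\subsection{The generalized Springer correspondence}

Let $m\in\frac12\Z$ and let $(\xi,\eta)$ be a bipartition. Sort the entries of the two rows
$$(\xi_k+m-2(k-1))_{k\geq1},\qquad(\eta_k-m-2(k-1))_{k\geq1}$$
into a sequence $z_1\geq z_2\geq\dots$, and put $\tilde\lambda_k=2z_k+2k-3$. Two entries that differ by less than $2$ lie in different rows. A {\it tie} is a pair $(k,k+1)$ with $z_k=z_{k+1}$. At each tie, $(\tilde\lambda_k,\tilde\lambda_{k+1})$ has the form $(b-1,b+1)$; replace it by $(b,b)$. The result is a partition $\Lambda_m(\xi,\eta)$, orthogonal if $m\in\Z$ and symplectic otherwise. Its terms in ties are exactly those congruent to $2m$ modulo $2$, zeros included. We call this parity {\it bad} and the other one {\it good}.

This is Lusztig's description \cite[\S\S11--13]{L2} of the unipotent class attached to $(\xi,\eta)$ in the series whose cuspidal class is $(2|m|-1,2|m|-3,\dots)$. For $m\geq0$, the trivial representation corresponds to the largest class of the series. Note that $\Lambda_{-m}(\xi,\eta)=\Lambda_m(\eta,\xi)$.

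\subsection{Multiplicities}

Fix two numbers $a',a''$ as in 1.3 and put $m^\pm=a'\pm a''$. In the unitary case exactly one of $m^+,m^-$ is an integer. Let $\gamma=(\gamma_{ij})_{i,j=\pm1}$ be a quadruple of partitions. Put
$$\lambda^+(\gamma)=\Lambda_{m^+}(\gamma_{++},\gamma_{--}),\qquad\lambda^-(\gamma)=\Lambda_{m^-}(\gamma_{+-},\gamma_{-+}),$$
and $\lambda(\gamma)=\lambda^+(\gamma)\cup\lambda^-(\gamma)$. Consider the products
$$s_{\alpha^+}(X_+)s_{\alpha^-}(X_-)s_{\beta^+}(Y_+)s_{\beta^-}(Y_-)\quad\text{that occur in}\quad\prod_{i,j}s_{\gamma_{ij}}(X_i,Y_j).$$
Each gives a pair $(u,v)$, where $u$ is the symbol of $(a',\alpha^+,\alpha^-)$ and $v$ that of $(a'',\beta^+,\beta^-)$. Let $\Sigma(\gamma)$ be the set of these pairs. Put
$$\mu(u,v)=\mu(u)\cup\mu(v),\qquad\kappa_k(u,v)=2(u_k+v_k)+2k-3.$$
We only consider data for which $\mu(u,v)\in{\cal P}(V)$ and $\lambda(\gamma)$ is a Jordan type for the dual group. Lemma 1.3 gives
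\begin{equation}\tag{1}
S_k(\tp\mu(u,v))=S_k(\kappa(u,v))+S_k(\theta)+e_k(u)+e_k(v).
\end{equation}

Write $\lambda^\pm$ and $\lambda$ for $\lambda^\pm(\gamma)$ and $\lambda(\gamma)$. We enumerate the terms of $\lambda$ as follows. First list the non-zero terms of $\lambda^+$ and $\lambda^-$ in non-increasing order, keeping the order within each partition and putting those of $\lambda^+$ first among equal terms. Then list the zero terms of just one of $\lambda^+,\lambda^-$, chosen so that $0$ has good parity for it if possible. The $k$-th term comes from an entry of one of the four rows of 1.4. It therefore carries a {\it letter} $(i_k,j_k)$, a part $g_k$ of $\gamma_{i_kj_k}$, and a modified value $\tilde\lambda_k$. Ties remain adjacent. So $S_k(\tilde\lambda)\leq S_k(\lambda)$, with equality at the corners of $\lambda$.

Let $n'_k$ be the number of $l<k$ with $i_l=i_k$, and $n''_k$ the number of $l<k$ with $j_l=j_k$. An earlier term contributes $2$ to $n'_k+n''_k$ if it has the same letter, $0$ if it has the opposite letter, and $1$ if it comes from the other partition. Hence
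\begin{equation}\tag{2}
g_k+(i_ka'-n'_k)+(j_ka''-n''_k)=w_k,\qquad\text{where } w_k=\tfrac12(\tilde\lambda_k+3)-k.
\end{equation}

\stmt{Lemma}{Let $(u,v)\in\Sigma(\gamma)$. Then $S_k(\kappa(u,v))\geq S_k(\lambda(\gamma))$ at each corner $k$ of $\lambda(\gamma)$, and $\mu(u,v)\leq d(\lambda(\gamma))$.}

Proof. There are partitions $\alpha_{ij},\beta_{ij}$ such that the coefficients $c^{\gamma_{ij}}_{\alpha_{ij}\beta_{ij}}$, $c^{\alpha^i}_{\alpha_{i+}\alpha_{i-}}$ and $c^{\beta^j}_{\beta_{+j}\beta_{-j}}$ are all non-zero. Let $N_{ij}$ be the number of $l\leq k$ with letter $(i,j)$. By 1.1(2),
$$\sum_iS_{N_{i+}+N_{i-}}(\alpha^i)+\sum_jS_{N_{+j}+N_{-j}}(\beta^j)\geq\sum_{i,j}S_{N_{ij}}(\alpha_{ij}+\beta_{ij})\geq\sum_{l\leq k}g_l.$$
Since $S_k(u)$ is at least the sum of any $k$ entries of $u$,
$$S_k(u)\geq\sum_iS_{N_{i+}+N_{i-}}(\alpha^i)+\sum_{l\leq k}(i_la'-n'_l),$$
and similarly for $v$. With (2) we get $S_k(u)+S_k(v)\geq S_k(w)$, that is, $S_k(\kappa(u,v))\geq S_k(\tilde\lambda)$. This proves the first assertion. By (1), $S_k(\tp\mu(u,v))\geq S_k(\lambda)-\iota$ at the corners of $\lambda$. We conclude by 1.1(1) and 1.2(2). $\square$

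\subsection{An existence statement}

\stmt{Proposition}{In the unitary case, assume that the non-zero terms of $\lambda^+(\gamma)$ and $\lambda^-(\gamma)$ have good parity. There is $(u,v)\in\Sigma(\gamma)$ such that $S_k(\kappa(u,v))\leq S_k(\lambda(\gamma))$ for all $k$ and $\mu(u,v)=d(\lambda(\gamma))$.}

Proof. Let $l$ be the number of non-zero parts of $\lambda$. We look for integers $x_k,y_k$, zero for $k>l$, with $x_k+y_k=g_k$. Put
$$u_k=x_k+i_ka'-n'_k,\qquad v_k=y_k+j_ka''-n''_k,$$
and $\delta'_k=u_k-u_{k+1}$, $\delta''_k=v_k-v_{k+1}$. By 1.5(2),
$$\delta'_k+\delta''_k=\Delta_k,\qquad\text{where }\Delta_k=1+\tfrac12(\tilde\lambda_k-\tilde\lambda_{k+1}).$$
We have $\Delta_k=0$ at a tie, $\Delta_k=1$ if $\lambda_k=\lambda_{k+1}$ and neither term is in a tie, and $\Delta_k>1$ otherwise. We require, for all $k$:

(a) $\delta'_k,\delta''_k\geq0$; moreover $\delta'_k>0$ if $i_k=i_{k+1}$, and $\delta''_k>0$ if $j_k=j_{k+1}$;

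(b) $\delta'_k+\delta'_{k+1}>0$ and $\delta''_k+\delta''_{k+1}>0$;

(c) if $\Delta_k\geq2$, then $\delta'_k>0$ and $\delta''_k>0$.

{\it The indices $k>l$.} The entries that give the zero terms of $\lambda^\pm$ alternate between its two rows, if ties are ordered suitably. They decrease by $2$ along each row, so the corresponding parts of $\gamma$ vanish. Let $N_{ij}$ count the letters $(i,j)$ among the first $l$, and put
$$b^+=2(m^+-N_{++}+N_{--}),\qquad b^-=2(m^--N_{+-}+N_{-+}).$$
Then $b^\pm$ is the difference between the first unused entries of the two rows of $\lambda^\pm$. It has absolute value $1$ if $0$ has good parity for $\lambda^\pm$, and is $0$ otherwise. Let $(i,j)$ be the letter of $l+1$ and $\epsilon=ij$. Then $ib^\epsilon\geq|b^{-\epsilon}|$, by our choice of the zero terms. With $x_k=y_k=0$ for $k>l$, we find
$$\delta'_{l+1}=\tfrac i2(b^\epsilon+b^{-\epsilon}),\qquad\delta''_{l+1}=\tfrac i2(b^\epsilon-b^{-\epsilon}).$$
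This pair is $(0,0)$, $(\frac12,\frac12)$, $(1,0)$ or $(0,1)$. Also $\delta'_k+\delta'_{k+1}=\delta''_k+\delta''_{k+1}=1$ for $k>l$. So (a), (b) and (c) hold for $k>l$.

{\it The indices $k\leq l$.} Choosing the $x_k$ amounts to choosing each $\delta'_k$ freely in $(i_k-i_{k+1})a'+\Z$. Suppose that $\Delta_k=1$. If the terms $k$ and $k+1$ come from the same partition $\lambda^\pm$, their entries differ by $1$, so both coordinates of the letter change. Otherwise exactly one coordinate changes.

In the unitary case take $\delta'_k=\frac12$ if $i_k\neq i_{k+1}$, and $\delta'_k=1$ otherwise. There are no ties, and equal terms come from the same partition, because the good parities of $\lambda^+$ and $\lambda^-$ are opposite. So either $\Delta_k>1$, or $\Delta_k=1$ and $\delta'_k=\frac12$. In both cases $\delta''_k>0$.

In the other cases $\Delta_k$ is an integer and $\delta'_k$ may be any integer. Take $(\delta'_k,\delta''_k)=(0,0)$ if $\Delta_k=0$, and $(1,\Delta_k-1)$ if $\Delta_k\geq2$. On each maximal interval of indices where $\Delta_k=1$, let $(\delta'_k,\delta''_k)$ alternate between $(1,0)$ and $(0,1)$. Such an interval passes from $\lambda^+$ to $\lambda^-$ at most once. So (a) imposes at most one condition on it, and one of the two alternating sequences satisfies that condition. Any index next to such an interval, or next to an index with $\Delta_k=0$, has $\Delta\geq2$; and $\Delta_l\geq2$. Hence (b) holds. This completes the construction.

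By (a) and (b), $u$ is non-increasing, and strictly decreasing on the set of indices with a given value of $i_k$. So the $x_k$ with $i_k=i$ are non-increasing and eventually zero. They form a partition $\alpha^i$, and $u$ is the symbol of $(a',\alpha^+,\alpha^-)$. In the same way the $y_k$ give partitions $\beta^j$, with symbol $v$. Let $\alpha_{ij}$ and $\beta_{ij}$ be formed by the $x_k$ and the $y_k$ with letter $(i,j)$. Then
$$\gamma_{ij}=\alpha_{ij}+\beta_{ij},\qquad\alpha^i=\alpha_{i+}\cup\alpha_{i-},\qquad\beta^j=\beta_{+j}\cup\beta_{-j}.$$
So $(u,v)\in\Sigma(\gamma)$ by 1.1(2). We have $\kappa(u,v)=\tilde\lambda$, which gives the first assertion.

Put $\nu=\tp\mu(u,v)=\tp\mu(u)+\tp\mu(v)$ and $\nu^\circ=\tp d(\lambda)$. Let $k$ be a corner of $\nu$. If $e_k(u)$ or $e_k(v)$ were $1$, then (c) would give $\delta'_k,\delta''_k\leq1$, and $k$ would not be a corner, by Lemma 1.3. So 1.5(1) and 1.2(2) give
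$$S_k(\nu)\leq S_k(\lambda)+S_k(\theta)\leq S_k(\nu^\circ)+\iota+S_k(\theta).$$
If $\theta_k\neq1$, this says $S_k(\nu)\leq S_k(\nu^\circ)$. If $\theta_k=1$, it says $S_k(\nu)\leq S_k(\nu^\circ)+1$, and the two sums have the same parity by 1.2(1). Hence $\nu\leq\nu^\circ$ by 1.1(1), that is, $\mu(u,v)\geq d(\lambda)$. Lemma 1.5 gives the reverse inequality. $\square$

\section{Characters in depth zero}

In this section $\pi$ is an irreducible representation of $G(F)$ of depth zero. The Jordan type of a nilpotent operator $X$ is written $\mu(X)$.

\subsection{Lattice functions}

Let $\varpi$ be a uniformizer of $F$. A point $x$ of the building is a self-dual lattice function $(V_{x,s})_{s\in\R}$. This is a decreasing, left continuous family of $\mathfrak o_E$-lattices with $V_{x,s+1}=\varpi V_{x,s}$ and
$$V_{x,(-s)+}=\{v;\ \langle v,V_{x,s}\rangle\subset\varpi\mathfrak o_E\}.$$
The Moy--Prasad lattice $\g_{x,r}$ consists of the $X\in\g(F)$ that map each $V_{x,s}$ into $V_{x,s+r}$. For $r>0$, the group $G_{x,r}$ consists of the $g$ such that $g-1$ does so \cite{Le}.

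The space $\gr_xV=\bigoplus_sV_{x,s}/V_{x,s+}$ is a graded module of rank $\dim V$ over $R={\mathbb F}_Q[\varpi,\varpi^{-1}]$, with a non-degenerate form. Non-zero homogeneous elements of $R$ are invertible. So linear algebra for graded $R$-modules is the same as over a field. As $p$ is odd, $\g_{x,r}/\g_{x,r+}$ is the space of skew endomorphisms of $\gr_xV$ of degree $r$. For $r>0$ it is identified with $G_{x,r}/G_{x,r+}$ by $g\mapsto g-1$. We write $\bar X$ for the class of $X$. We note:

(1) an isometry of degree $0$ between two such graded spaces lifts to an isometry that respects the lattice functions.

Indeed, take any lift $A$ respecting them and replace it by $A(A^*A)^{-1/2}$. The binomial series converges because its coefficients lie in $\Z[\frac12]$.

Let $r\geq0$. A nilpotent $X\in\g_{x,-r}$ is {\it normal} for $(x,r)$ if $V$ has a basis made of Jordan chains $v,Xv,\dots,X^{j-1}v$ with the following properties.
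\begin{itemize}
\item The basis splits $x$, and $\deg X^kv=\deg v-kr$.
\item Each chain $(X^kv)$ is paired with one chain $(X^kv')$ of the same length, possibly itself, and is orthogonal to all the others. Moreover $\langle X^kv,X^{k'}v'\rangle=0$ unless $k+k'=j-1$.
\end{itemize}
In that case $\mu(\bar X)=\mu(X)$. Put $h(v)=\deg v-(j-1)r/2$. Self-duality of $x$ means that $h(v)+h(v')$ is the valuation of $\langle v,X^{j-1}v'\rangle$; in particular it is an integer. We have:

(2) for each $r$, every nilpotent $X\in\g(F)$ is normal for some $(x,r)$;

(3) every nilpotent skew endomorphism $Y$ of $\gr_xV$ of degree $-r$ equals $\bar X$ for some $X$ normal for $(x,r)$.

Recall the usual construction of such bases in characteristic different from $2$. Let $j$ be the largest part of $\mu(Y)$, and $M$ a complement to $\ker Y^{j-1}$. The form $\langle v,Y^{j-1}v'\rangle$ is non-degenerate on $M$. For $k=1,\dots,j-1$ in turn, modify $M$ by a map $v\mapsto v+Y^kBv$, with $B\in{\rm End}(M)$, so that $\langle v,Y^{j-1-k}v'\rangle$ vanishes on it. Decompose $M$ into lines and hyperbolic planes, and continue in the orthogonal complement of $\sum_kY^kM$. Applied to $X$ over $E$, this gives (2), by assigning degrees subject to the self-duality condition. Applied to $Y$ with homogeneous choices, it gives a homogeneous basis of $\gr_xV$. Lift one Gram coefficient for each pair of chains, respecting its symmetry. This defines a space over $E$ with a lattice function and a normal operator, whose graded space is $(\gr_xV,Y)$. Then (1) gives (3).

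\subsection{A conjugation lemma}

Let $X\in\g_{x,-r}$ be nilpotent. A grading $V=\bigoplus_{w\in\R}V(w)$ by {\it weights} is {\it adapted} if it splits every $V_{x,s}$, if $V(w)\perp V(w')$ for $w+w'\neq0$, and if $X$ is homogeneous, say of weight $c$. Such a grading passes to $\gr_xV$ and to its endomorphisms. Taking adjoints preserves weights.

\stmt{Lemma}{Fix an adapted grading. Let $Z$ be a skew endomorphism of $\gr_xV$ of degree $-r$, whose weights are all $<c$ or all $>c$. If $\bar X+Z$ is nilpotent, then $\mu(\bar X+Z)\geq\mu(\bar X)$. In case of equality, $\bar X+Z$ and $\bar X$ are conjugate under the stabilizer of $x$ in $G(F)$.}

Proof. Changing the sign of the grading if necessary, assume that the weights are $<c$. The leading term of an element is its non-zero component of largest weight. The leading terms of a graded submodule span a graded submodule of the same rank. Those of $\ker(\bar X+Z)^k$ lie in $\ker\bar X^k$, which proves the inequality.

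Suppose that equality holds. The module of endomorphisms $A$ with $(\bar X+Z)A=A\bar X$ then has the same rank as the commutant of $\bar X$. Its leading terms lie in this commutant, so they span it. Hence there is such an $A$ of degree $0$ with leading term $1$. Taking adjoints shows that $A^*A$ commutes with $\bar X$. So $A(A^*A)^{-1/2}$ is an isometry that conjugates $\bar X$ to $\bar X+Z$. Its leading term is $1$, so its determinant is $1$. By 2.1(1) it lifts to an element of $G(F)$ fixing $x$. $\square$

\subsection{Changing the depth}

Fix a character $\psi$ of $F$ of conductor $\varpi\mathfrak o_F$. For $r>0$ and $X\in\g_{x,-r}$, the formula $\psi_X(g)=\psi({\rm trace}_F(X(g-1)))$ defines a character of $G_{x,r}/G_{x,r+}$. The map $\bar X\mapsto\psi_X$ is a bijection onto the characters of this group. Let $m(x,r,\bar X)$ be the multiplicity of $\psi_X$ in $\pi$. Since $\pi$ has depth zero, it vanishes unless $\bar X$ is nilpotent \cite[Theorem 3.5]{MP}. Let ${\cal M}$ be the set of the $\mu(\bar X)$, over all $x$, $r>0$ and $\bar X$ with $m(x,r,\bar X)\neq0$.

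Let $X$ be normal for $(x,r)$, and fix an adapted grading. For $t\in\R$, let $x_t$ be obtained from $x$ by adding $tw$ to the degrees in $V(w)$, and put $r_t=r-ct$. Then $X\in\g_{x_t,-r_t}$, and its class on $\gr_{x_t}V$ still has type $\mu(X)$.

\stmt{Lemma}{Suppose that $m(x,r,\bar X)\neq0$ and that $\mu(X)$ is maximal in ${\cal M}$. Then $m(x_t,r_t,\bar X)\neq0$ whenever $r_t>0$.}

Proof. It suffices to show that non-vanishing is a locally constant property of $t$. We write the argument at $t=0$; it is the same at every point. For small $t\neq0$ we have $G_{x,r+}\subset G_{x_t,r_t}\subset G_{x,r}$. The image of the middle group in $\g_{x,r}/\g_{x,r+}$ is the sum of the weight spaces with $t(w+c)\geq0$. Hence
$$m(x_t,r_t,\bar X)=\sum_Zm(x,r,\bar X+Z),$$
where $Z$ runs over the elements whose weights satisfy $t(w-c)>0$. By Lemma 2.2 and the maximality of $\mu(X)$, each non-zero term equals $m(x,r,\bar X)$. The terms are non-negative and $Z=0$ is among them. So the sum is non-zero if and only if $m(x,r,\bar X)$ is. $\square$

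\subsection{Reduction to finite groups}

Call a lattice function $y$ a {\it vertex} if its jumps lie in $\frac12\Z$. The reductive quotient at $y$ is the product of the two connected classical groups acting on the pieces of degrees $0$ and $\frac12$ of $\gr_yV$. Let ${\cal K}(\pi)$ be the set of irreducible constituents of the representations $\pi^{G_{y,0+}}$ of these quotients, as $y$ runs over the vertices.

\stmt{Proposition}{$\WF(\pi)$ is the set of maximal elements of $\{\mu(\sigma);\ \sigma\in{\cal K}(\pi)\}$.}

Proof. We show that both sets equal the set of maximal elements of ${\cal M}$. For a normal $X$, the {\it Dynkin grading} gives $X^kv$ the weight $2k-j+1$, where $j$ is the length of the chain. It is adapted, with $c=2$.

There is $r_0$, independent of $x$, such that for $r\geq r_0$ the character expansion holds on $G_{x,r}=\exp\g_{x,r}$, and $\psi_X(\exp Y)=\psi({\rm trace}_F(XY))$. Up to a positive factor we then have
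\begin{equation}\tag{1}
m(x,r,\bar X)=\sum_{\cal O}c_{\cal O}(\pi)\,I_{\cal O}(X+\g_{x,(-r)+}).
\end{equation}
If $X'$ is a nilpotent element of this coset, the rank of $X'^k$ is at least that of $\bar X^k$, so $\mu(X')\geq\mu(\bar X)$. By 2.1(3) and Lemma 2.3 for the Dynkin grading, a maximal element of ${\cal M}$ is realized with $r\geq r_0$. By (1), it is bounded above by an element of $\WF(\pi)$.

Conversely, let ${\cal O}$ have its type in $\WF(\pi)$ and $c_{\cal O}(\pi)\neq0$. Take $X\in{\cal O}$, normal for some $(x,r_0)$. Every orbit that contributes to (1) has the same type as ${\cal O}$, so it is maximal among the orbits with non-zero coefficient. Its coefficient is then positive \cite[Corollaire I.17]{MW}. As ${\cal O}$ itself contributes, $\mu(X)\in{\cal M}$. Thus $\WF(\pi)$ is the set of maximal elements of ${\cal M}$.

Now let $y$ be a vertex, and let $X$ be normal for $(y,0)$, with its Dynkin grading. For small $\varepsilon>0$, the group $G_{y_{-\varepsilon},2\varepsilon}$ is the inverse image of the unipotent subgroup of weights $\leq-2$ in the reductive quotient at $y$. The representation of the quotient induced by $\psi_X$ is a multiple of $\Gamma_{\bar X}$, by Kawanaka's definition. So

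(2) $m(y_{-\varepsilon},2\varepsilon,\bar X)\neq0$ if and only if $\Gamma_{\bar X}$ and $\pi^{G_{y,0+}}$ have a common constituent.

By 1.3(1) and 2.1(3), it follows that $\mu(\sigma)\in{\cal M}$ for all $\sigma\in{\cal K}(\pi)$.

Conversely, realize a maximal element of ${\cal M}$ by an $X$ normal for $(x,r)$. For each pair of distinct paired chains $(X^kv)$, $(X^kv')$, give the first the weight $-h(v)$ and the second the weight $h(v)$. Give the self-paired chains the weight $0$. This grading is adapted, with $c=0$. By Lemma 2.3 we may replace $x$ by $x_1$, and so assume that all $h(v)$ lie in $\frac12\Z$. Now use the Dynkin grading. At $y=x_{r/2}$ the vector $X^kv$ has degree $h(v)$. So $y$ is a vertex and $X$ is normal for $(y,0)$. Lemma 2.3, (2) and 1.3(1) give $\mu(X)\leq\mu(\sigma)$ for some $\sigma\in{\cal K}(\pi)$. $\square$

\section{Wave fronts}

\subsection{Reminders on the parametrization}

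We state the facts that we use from \cite{L5,S2}. They are also reviewed in \cite[\S\S3--4]{CMO2} and, for $SO(2n+1)$, in \cite{W2}.

Let $\pi$ be irreducible of unipotent reduction. It contains a cuspidal unipotent representation of a reductive quotient $GL_1({\mathbb F}_Q)^N\times H'\times H''$, unique up to association. The classical factors $H',H''$ give numbers $a',a''$ as in 1.3. In the orthogonal case we pass to the full orthogonal group, choosing an irreducible representation above $\pi$. This affects neither $\lambda(\pi)$ nor the symbols below, and it supplies a generator of parameter $1$ when $a'$ or $a''$ is zero. Then $\pi$ corresponds to a simple module $M$ of the affine Hecke algebra of type $\tilde C_N$ with parameters
$$Q^{2a'},Q,\dots,Q,Q^{2a''}.$$
Omitting one generator gives a subalgebra of type $B_{N'}\times B_{N-N'}$. The elements of ${\cal K}(\pi)$ are unipotent. Their labels are those of the constituents of the restrictions of $M$ to these subalgebras.

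Suppose that $\pi$ is tempered, and that the unitary part of the central character of $M$ has $N^+$ coordinates $1$ and $N^-=N-N^+$ coordinates $-1$. The reduction theorems of \cite{L3} attach to $M$ two tempered simple modules $M^\pm$ with real central character. They are modules over the graded Hecke algebras of type $B_{N^\pm}$ with parameter ratios $m^\pm=a'\pm a''$. These are the algebras of the generalized Springer series of 1.4. By \cite{L6}, $M^\pm$ is the standard module of a unipotent class $\lambda^\pm$ with a local system. We have $\lambda(\pi)=\lambda^+\cup\lambda^-$, and:

(1) each constituent $(\xi,\eta)$ of the Weyl group representation $M^\pm\otimes\sgn$ satisfies $\Lambda_{m^\pm}(\xi,\eta)\geq\lambda^\pm$, with equality for one of them.

We call such a $\pi$ {\it basic}, provided that, in the unitary case, the non-zero terms of $\lambda^\pm$ have good parity.

For general $\pi$, let $I(\pi)$ be the standard module with Langlands quotient $\pi$. The parametrization is compatible with the Langlands classification and with the induction of tempered representations. Separating the self-dual part of good parity of the parameter gives, in the Grothendieck group,
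\begin{equation}\tag{2}
I(\pi)=\chi_1\St_{b_1}\times\dots\times\chi_s\St_{b_s}\rtimes\pi_0,\qquad\lambda(\pi)=\lambda(\pi_0)\cup\bigcup_i(b_i,b_i).
\end{equation}
Here $\pi_0$ is basic, $\St_b$ is the Steinberg representation of $GL_b(E)$, and the $\chi_i$ are unramified characters. If each $\chi_i$ is replaced by an unramified character of square $1$, the induced representation becomes a sum of tempered representations with the same $\lambda$. The sign $\chi_i(\varpi)$ decides whether $(b_i,b_i)$ is added to $\lambda^+$ or to $\lambda^-$. So the signs can be chosen to make all the summands basic.

We shall also need:

(3) if $\pi'\neq\pi$ is a constituent of $I(\pi)$, then $\lambda(\pi')\not\leq\lambda(\pi)$.

To see this, write $|\chi_i|=|\cdot|_E^{t_i}$. The infinitesimal character depends only on the cuspidal support. The sum of the $(\log_Q|z|)^2$ over its eigenvalues $z$ is
$$\tfrac1{12}\sum_k(\lambda(\pi)_k^3-\lambda(\pi)_k)+2\sum_ib_it_i^2.$$
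The second sum is the squared length of the Langlands exponent, which is strictly smaller for $\pi'$ \cite[XI.2.13]{BW}. Hence $\sum\lambda(\pi')_k^3>\sum\lambda(\pi)_k^3$. By convexity this is incompatible with $\lambda(\pi')\leq\lambda(\pi)$.

\subsection{Restriction to the vertices}

Let $\Sigma(\pi)$ be the set of pairs of symbols $(u,v)$ of the elements of ${\cal K}(\pi)$. For a representation of finite length, take the union over its constituents. This set depends only on the restrictions to compact subgroups.

\stmt{Lemma}{Let $\pi$ be irreducible of unipotent reduction. Then $\Sigma(D(I(\pi)))$ is a finite union of sets $\Sigma(\gamma)$ with $\lambda(\gamma)\geq\lambda(\pi)$. One of these $\gamma$ has $\lambda(\gamma)=\lambda(\pi)$ and satisfies the hypothesis of Proposition 1.6.}

Proof. The involution $D$ commutes with induction \cite{Au}. Changing the $\chi_i$ in 3.1(2) therefore does not change the restriction of $D(I(\pi))$ to compact subgroups. So we may assume that $\pi$ is basic, and then $I(\pi)=\pi$.

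The affine Weyl group is the wreath product ${\cal D}\wr\mathfrak S_N$, where ${\cal D}$ is the infinite dihedral group on two generators $s',s''$. Replace $Q$ by $Q^t$ and scale the real part of the central character by $t$. The reduction theorems give a continuous family of modules $M_t$, $0\leq t\leq1$, with $M_1=M$; see \cite[\S4]{S1} or \cite[\S3]{CMO2}. The module $M_0$ is induced from the representation $M^+\otimes M^-$ of $({\cal D}\wr\mathfrak S_{N^+})\times({\cal D}\wr\mathfrak S_{N^-})$. Here the finite Weyl groups act as in 3.1(1), and each copy of $s's''$ acts on $M^\pm$ by $\pm1$. The finite subalgebras are semisimple for all $t$, so the labels of the restrictions do not depend on $t$. By \cite{Ka}, $D$ acts on modules by the Iwahori--Matsumoto involution. Hence the labels for $D(\pi)$ are those of $M_0\otimes\sgn$.

Let $\chi_{ij}$ be the character $s'\mapsto i$, $s''\mapsto j$ of ${\cal D}$. Take a constituent $(\gamma_{++},\gamma_{--})$ of $M^+\otimes\sgn$ and a constituent $(\gamma_{+-},\gamma_{-+})$ of $M^-\otimes\sgn$. They contribute to $M_0\otimes\sgn$ the representation induced from $\prod_{i,j}{\cal D}\wr\mathfrak S_{|\gamma_{ij}|}$, where the factor $(i,j)$ acts through $\chi_{ij}$ and the Specht module of $\gamma_{ij}$. By Mackey's formula, the restrictions of this representation to the subgroups $(\langle s'\rangle\wr\mathfrak S_{N'})\times(\langle s''\rangle\wr\mathfrak S_{N-N'})$ have generating function $\prod s_{\gamma_{ij}}(X_i,Y_j)$. So its contribution is $\Sigma(\gamma)$, and 3.1(1) gives the lemma. $\square$

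For $SO(2n+1)$, this description of the restrictions of a basic representation is \cite[Proposition 1.11]{W2}.

\subsection{Proof of Theorem 1}

Put $\lambda=\lambda(\pi)$. By Proposition 2.4, we must show that $d(\lambda)$ is the largest of the $\mu(u,v)$ for $(u,v)\in\Sigma(D(\pi))$.

Such a pair lies in $\Sigma(D(I(\pi)))$, hence in some $\Sigma(\gamma)$ with $\lambda(\gamma)\geq\lambda$. By Lemma 1.5, $\mu(u,v)\leq d(\lambda(\gamma))\leq d(\lambda)$.

By Lemma 3.2 and Proposition 1.6, there is $(u,v)\in\Sigma(D(I(\pi)))$ with $\mu(u,v)=d(\lambda)$ and $S_k(\kappa(u,v))\leq S_k(\lambda)$ for all $k$. It lies in $\Sigma(D(\pi'))$ for some constituent $\pi'$ of $I(\pi)$. By Lemma 3.2 applied to $\pi'$, it lies in some $\Sigma(\gamma')$ with $\lambda(\gamma')\geq\lambda(\pi')$. At the corners of $\lambda(\gamma')$, Lemma 1.5 gives
$$S_k(\lambda(\gamma'))\leq S_k(\kappa(u,v))\leq S_k(\lambda).$$
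So $\lambda(\pi')\leq\lambda(\gamma')\leq\lambda$ by 1.1(1), and $\pi'=\pi$ by 3.1(3). Thus $(u,v)\in\Sigma(D(\pi))$. The last assertion of the theorem follows because $D$ permutes the irreducible representations of unipotent reduction. $\square$

\subsection{A family of representations of depth zero}

From now on $G=SO(2n+1)$. After scaling the form, the reductive quotients at the vertices are the groups $SO_{2n'+1}\times SO^\pm_{2n''}$ with $n'+n''=n$. The sign is $+$ if $G$ is split and $-$ otherwise.

Call a monic irreducible polynomial over $\Fq$ {\it elliptic} if it is self-reciprocal of even degree. There are $(q-1)/2$ of degree $2$. There is one of each degree $2k$, namely the minimal polynomial of an element of order $q^k+1$.

Let $s$ be a semisimple element of the dual of a finite special orthogonal group, with characteristic polynomial $\prod P^{m_P}$ and all $P$ elliptic. In even dimension, the sign of the group is $(-1)^{\sum m_P}$. The centralizer of $s$ is the twisted Levi subgroup $\prod U_{m_P}(q^{\deg P/2})$. Deligne--Lusztig induction gives a bijection $(\sigma_P)\mapsto\sigma$ from its unipotent representations onto the series of $s$. This bijection is compatible with Harish-Chandra induction and preserves cuspidality. By 1.3(1), ${\cal O}_\sigma$ is induced from the geometric Levi subgroup $\prod GL_{m_P}^{\deg P/2}$. That is:

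(1) $\mu(\sigma)$ is the largest orthogonal partition bounded above by $\sum_P(\deg P)\,\mu(\sigma_P)$ in even dimension, and by $(1)+\sum_P(\deg P)\,\mu(\sigma_P)$ in odd dimension.

For $U_m$, the partition $\mu$ is $(1^m)$ for the trivial representation and $(m)$ for the Steinberg representation. It is $(2,1)$ for the cuspidal unipotent representation of $U_3$. For $m=2,3$, the unipotent principal series consists of $1$ and $\St$.

Choose the following data:
\begin{itemize}
\item distinct elliptic polynomials $P_1,\dots,P_h$, of degrees $e_1,\dots,e_h$;
\item a product $f'$ of elliptic polynomials with multiplicities $1$ or $3$, of degree $2n_1$, divisible by no $P_i^2$;
\item a square-free product $f''$ of elliptic polynomials other than the $P_i$, of degree $2n_2>0$.
\end{itemize}
Suppose that $n=n_1+n_2+\sum e_i$, and that $f''$ has an even number of factors if and only if $G$ is split. These polynomials define a cuspidal representation $\tau=\rho_1\otimes\dots\otimes\rho_h\otimes\tau'\otimes\tau''$ of
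$$GL_{e_1}(\Fq)\times\dots\times GL_{e_h}(\Fq)\times SO_{2n_1+1}(\Fq)\times SO^\pm_{2n_2}(\Fq).$$
This group is the reductive quotient of the facet $0<z_1<\dots<z_h<\frac12$ in an affine subspace ${\cal A}\simeq\R^h$ of an apartment, where $z_i$ is the degree of the $i$-th linear block. For $I\subset\{1,\dots,h\}$, let $y_I$ be the vertex with $z_i=\frac12$ for $i\in I$ and $z_i=0$ otherwise. At $y_I$, the Harish-Chandra series of $\tau$ has polynomials
$$f'\prod_{i\notin I}P_i^2,\qquad f''\prod_{i\in I}P_i^2.$$
A member of this series is given by choosing $1$ or $\St$ for each $i$. The choice is made on the factor $U_2$ or $U_3$ attached to $P_i$, which lies in the first group if $i\notin I$ and in the second if $i\in I$.

\stmt{Lemma}{Choose $t'_i,t''_i\in\{1,\St\}$ for each $i$. Let $\sigma_I$ be given by $t'_i$ for $i\notin I$ and by $t''_i$ for $i\in I$. There is an irreducible representation $\pi$ of depth zero such that ${\cal K}(\pi)$ consists of the conjugates of the $\sigma_I$. It is square-integrable if, for all $i$, $P_i$ divides $f'$, $t'_i=\St$ and $t''_i=1$.}

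Proof. The $\rho_i$ are self-dual and pairwise distinct, and the $e_i$ are even. The representation $\tau''$ is not invariant under $O^\pm_{2n_2}(\Fq)$, because $f''$ has no root $\pm1$. So the stabilizer of $\tau$ in the relative affine Weyl group is ${\cal D}^h$, generated by the reflections $z_i\mapsto-z_i$ and $z_i\mapsto1-z_i$. Put $q_i=q^{e_i/2}$. The parameter of such a reflection is the degree of $\St$ for the corresponding unitary group: $q_i$ for $U_2$ and $q_i^3$ for $U_3$. No parameter equals $1$. By \cite[Theorem 7.12]{Mo}, the Hecke algebra of $\tau$ is therefore the Iwahori--Hecke algebra of ${\cal D}^h$ with these parameters. Call its generators $T'_i,T''_i$. The $T'_i$ generate the finite Hecke algebra at $y_\emptyset$, and the $T''_i$ generate the one at $y_{\{1,\dots,h\}}$.

Let $\chi$ be the character that sends a generator to $-1$ if its label is $\St$, and to its parameter if its label is $1$. Let $\pi$ be the corresponding irreducible representation. It contains $\tau$ with multiplicity one. The $h!$ open simplices of the cube $[0,\frac12]^h$ all have $y_\emptyset$ in their closure, and Harish-Chandra restriction does not depend on the parabolic subgroup. So $\tau$ has multiplicity one for each of them. Hence at each vertex and each edge of the cube, exactly one constituent of the invariants of $\pi$ lies in the series of $\tau$.

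At $y_\emptyset$ this constituent has the labels $t'_i$, and at the opposite vertex it has the labels $t''_i$. For $j\notin I$, the constituents at $y_I$ and $y_{I\cup\{j\}}$ both occur in representations induced from the constituent on the edge joining them. So they have the same label for each $i\neq j$. It follows that the constituent at $y_I$ is $\sigma_I$.

Any element of ${\cal K}(\pi)$ has cuspidal support associate to $\tau$ \cite{MP}. After conjugation it lies in the series of $\tau$ at a vertex of ${\cal A}$, and ${\cal D}^h$ moves this vertex to some $y_I$. This proves the first assertion.

By \cite{BHK}, $\pi$ is square-integrable if $\sum_w|\chi(T_w)|^2q_w^{-1}$ converges, where $q_w$ is the product of the parameters in a reduced expression of $w$. Under the stated hypothesis, each $T'_i$ contributes the factor $q_i^{-3}$ and each $T''_i$ the factor $q_i$. The two generators alternate in the reduced words of ${\cal D}$, so the sum converges. $\square$

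By Proposition 2.4, $\WF(\pi)$ is the set of maximal elements among the $\mu(\sigma_I)$.

\subsection{Proof of Theorem 2}

(i) Take $h=1$, $e_1=2$ and $t'_1=t''_1=1$. Take $f'$ elliptic and different from $P_1$. By 3.4(1),
$$\mu(\sigma_\emptyset)=(2n_1+3,1,1)\cup(2n_2-1,1),\qquad\mu(\sigma_{\{1\}})=(2n_1+1)\cup(2n_2+1,3).$$
If $n_1\geq n_2$, the first partition has the larger $S_1$ and the second has the larger $S_3$. So they are incomparable. For the non-split group take $f''$ of degree $2$, so that $n_2=1$ and $n_1=n-3$. For the split group take for $f''$ a product of two polynomials of degree $2$, so that $n_2=2$ and $n_1=n-4$. There are enough polynomials when $q\geq7$. We obtain the sets in the statement.

(ii) Take $e_i=2^i$ and put $e=\sum e_i=2^{h+1}-2$. Let $P_0$ be elliptic of degree $e+2$, and let $f'=P_0^3P_1\cdots P_h$. Let $f''$ have degree $6(e+2)$. It is irreducible if $G$ is not split, and has two factors, of degrees $2(e+2)$ and $4(e+2)$, if $G$ is split. Then $n=6e+9=12\cdot2^h-3$. Take $t'_i=\St$ and $t''_i=1$, so that $\pi$ is square-integrable.

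Put $c=\sum_{i\in I}e_i$. It takes the $2^h$ values $0,2,\dots,e$. By 3.4(1), the two factors of $\sigma_I$ give $(5e+5-2c,\,e+1,\,1)$ and $(6e+11+c,\,c+1)$. Hence
$$\mu(\sigma_I)=(6e+11+c,\ 5e+5-2c,\ e+1,\ c+1,\ 1).$$
As $c$ grows, $S_1$ increases strictly and $S_2$ decreases strictly. So these partitions are pairwise incomparable. For a partition $\mu$ with five parts, all odd, the centralizer has dimension $\frac12(\sum_k(2k-1)\mu_k-5)$. Here this is $c$ plus a constant, so the dimensions are distinct. $\square$

\section*{Index of notation}

$a$ 1.3; $a',a''$ 1.5, 3.1; $d$ 1.2; $e_k(u)$ 1.3; $\gr_xV$ 2.1; $I(\pi)$ 3.1; $\iota$ 1.2; ${\cal K}(\pi)$ 2.4; $\kappa(u,v)$ 1.5; $\Lambda_m$ 1.4; $\lambda(\gamma)$ 1.5; $m^\pm$ 1.5; $m(x,r,\bar X)$ 2.3; ${\cal M}$ 2.3; $\mu(\sigma)$, $\mu(u)$ 1.3; $\mu(u,v)$ 1.5; ${\cal P}(V)$ 1.2; $Q$ 1.3; $S_k$ 1.1; $\Sigma(\gamma)$ 1.5; $\Sigma(\pi)$ 3.2; $\sigma_I$ 3.4; $\theta_k$ 1.2.

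\end{document}
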